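\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\per}{per}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\VV}{\mathbb V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\dbar}{\bar\partial}

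\title{Rank Bounds for Canonical Representations of Surface Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study complex representations of the fundamental group of a closed surface of genus $g$ that have finite orbit under the mapping class group. We show that such a representation has finite image if its rank is at most $cg/\log g$, where $c>0$ is an absolute constant. In the same range, local systems of geometric origin on a very general curve have finite monodromy.

The earlier bounds, due to Landesman and Litt, are of order $\sqrt g$. There is an example of rank $2g+1$ with infinite image, so our first bound is optimal up to a factor of order $\log g$. The proof combines the vanishing of an exterior power, similar to one in Grigoriev's relations among characteristic classes, with a random walk on a hyperbolic surface.
\end{abstract}

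\maketitle

\section{Introduction}

Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$, and let $\pi$ be its fundamental group. The mapping class group $\Mod_g$ acts on $\pi$ by outer automorphisms, and so it acts on the isomorphism classes of representations $\rho\colon\pi\to\GL_r(\CC)$. As in \cite{LL1}, we call $\rho$ \emph{canonical} if its orbit is finite. Such representations arise from local systems on the total spaces of families of curves that dominate the moduli space $\cM_g$.

Every representation with finite image is canonical. For an example with infinite image, let $\pi$ act on $H_1(\Sigma_g;\CC)$ by translations. This affine action is a linear representation of rank $2g+1$, and its class is fixed by $\Mod_g$. Write $r(g)$ for the least rank of a canonical representation with infinite image. Landesman and Litt \cite{LL1} proved that $r(g)\ge\sqrt{g+1}$, and raised the question of how far this bound is from the truth. Our first main result answers the question up to a logarithm.

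\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all $g\geq 2$, every canonical representation $\rho\colon\pi\to\GL_r(\CC)$ with $r\le cg/\log g$ has finite image. Thus
\[ cg/\log g<r(g)\le 2g+1, \]
and $\log r(g)/\log g\to1$ as $g\to\infty$.
\end{theorem}

One step of our proof resembles the idea behind Grigoriev's relations among Miller--Morita--Mumford classes \cite{Gr}. He writes a class as the contraction of a product $\iota\cup\kappa$, where $\iota$ has odd degree and coefficients of rank $k$. Then $\iota^{k+1}$ is alternating and vanishes, and so does the $(k+1)$st power of the original class. Our problem is governed by the cohomology of a bundle $\Hom(E,F)$, and the square root in the earlier bound comes from its rank $\rk E\cdot\rk F$. We build a pairing out of periods of $\Hom(E,F)$-valued forms, and factor it through coefficients of rank only $2(\rk E+\rk F)$. We then show that, on a suitable surface, the pairing has rank of order at least $g/\log g$.

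\subsection{Variations of Hodge structure and very general curves}
A family of smooth projective curves is \emph{versal} if its base is \'etale over $\cM_g$ (see Section~\ref{sec:versal}). Our second main result is an ingredient in the proof of the first. It holds with the same constant $c$.

\begin{theorem}\label{thm:vhs}
Let $\VV$ be a polarizable complex variation of Hodge structure on the total space of a versal family of curves of genus $g$. If $\rk\VV\le cg/\log g$, then the restriction of $\VV$ to each fiber is unitary.
\end{theorem}

Call a complex curve \emph{very general} if its moduli point lies on no proper subvariety of $\cM_g$ defined over $\overline{\mathbb Q}$. A local system on a curve is \emph{of geometric origin} if, on some dense Zariski open subset $U$, it is a subquotient of $R^ih_*\CC$ for a smooth projective morphism $h\colon Y\to U$.

\begin{corollary}\label{cor:geometric}
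On a very general curve of genus $g$, every local system of geometric origin and of rank at most $cg/\log g$ has finite monodromy. In particular, every abelian scheme of relative dimension at most $cg/(2\log g)$ over such a curve is isotrivial.
\end{corollary}

\subsection{Comparison with known results}
The best earlier bounds known to us are those of Landesman and Litt. They prove Theorem~\ref{thm:main} for $r<\sqrt{g+1}$ in \cite{LL1}, and Theorem~\ref{thm:vhs} and Corollary~\ref{cor:geometric} for ranks below $2\sqrt{g+1}$ in \cite{LL2}. Their theorems also allow punctures, while we treat only closed surfaces. Our constant is small, so their bounds remain better in small genus. We do not know whether the factor $\log g$ can be removed.

A third result concerns the conjecture of Putman and Wieland \cite{PW} on finite orbits in the homology of covers of $\Sigma_g$. For unitary $\rho_1$ and $\rho_2$, the method of \cite{LL1,LL3} excludes nonzero classes with finite orbit in $H^1(\pi;\Hom(\rho_1,\rho_2))$ when the \emph{product} of the ranks is less than $g$. Theorem~\ref{thm:triple} does so when their \emph{sum} is less than a constant times $g/\log g$.

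The reduction of these questions to vector bundles on a curve, and the overall plan of Section~\ref{sec:finite}, are taken from \cite{LL1,LL2}. The use of Harder--Narasimhan filtrations in this setting goes back to \cite{BHH}. Our contribution is Theorem~\ref{thm:technical}, which replaces the Clifford-type estimates of Landesman and Litt. Three other precedents should be mentioned. Evaluating commutators on a generic vector and covector is a device that we recall from the answer of Kionke and Schesler \cite{KS} to a question of Ab\'ert. The proof of Lemma~\ref{lem:walk}(c) follows Ball's argument that Hilbert space has Markov type two \cite{Ba}. Spectral gaps were applied to the Putman--Wieland problem, in a different way, by Markovi\'c and To\v si\'c \cite{MT}.

\subsection{Outline of the paper}
Section~\ref{sec:defs} fixes the definitions, states the main technical result, Theorem~\ref{thm:technical}, and deduces Theorem~\ref{thm:vhs} from it. Sections~\ref{sec:exterior} and~\ref{sec:remainder} prove Theorem~\ref{thm:technical}: the first gives the algebraic half of the argument, and the second the analytic half. Section~\ref{sec:finite} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:geometric}.

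\section{Definitions and the main technical result}\label{sec:defs}

\subsection{Versal families}\label{sec:versal}
A \emph{versal family} is a smooth projective family $q\colon\cC\to M$ of curves of genus $g$, over a smooth connected quasi-projective variety, whose classifying map to the moduli stack $\cM_g$ is \'etale. We use the following standard properties.
\begin{itemize}
\item The image of $M$ in $\cM_g$ is Zariski open, and the Kodaira--Spencer map $T_mM\to H^1(X,T_X)$ is an isomorphism at every fiber $X=\cC_m$.
\item The image of $\pi_1(M)$ in $\Mod_g$ has finite index.
\item After base change along an \'etale map from a connected variety, we may arrange that this image lies in any given subgroup of finite index, and that $q$ has a section. Then $\pi_1(\cC)=\pi\rtimes\pi_1(M)$.
\end{itemize}

\subsection{Schiffer classes}
Let $\cH$ be a holomorphic vector bundle on a compact Riemann surface $X$, and let $z$ be a coordinate centered at $x\in X$. The exact sequence $0\to\cH\to\cH(x)\to\cH(x)|_x\to0$ sends the principal part $R/z$, where $R\in\cH_x$, to a \emph{Schiffer class}
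\[ \delta_x(R)\in H^1(X,\cH). \]
This class is natural in $\cH$, and a change of coordinate only rescales it. It vanishes exactly when $R/z$ is the principal part of a global section of $\cH(x)$.

\subsection{A supply of test surfaces}
We give Riemann surfaces their hyperbolic metrics.

\begin{definition}
Let $T>0$. A compact Riemann surface of genus $g\ge2$ is \emph{$T$-good} if the first nonzero eigenvalue of its Laplacian is at least $10^{-3}$, and the points of injectivity radius at least $2T$ make up at least half of its area.
\end{definition}

\begin{fact}[{Mirzakhani \cite[\S4]{Mi}; see also \cite{Mk}}]\label{fact:good}
For fixed $T$, the Weil--Petersson probability that a surface of genus $g$ is $T$-good tends to $1$ as $g\to\infty$.
\end{fact}

A proper subvariety of $\cM_g$ has measure zero. So, once $g$ is large in terms of $T$, every versal family has a $T$-good fiber.

\subsection{Where the bounds come from}
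We write $\mu(E)=\deg E/\rk E$. A bundle is \emph{polystable} if it is a direct sum of stable bundles of one slope, and $\End(E)$ denotes its algebra of global holomorphic endomorphisms.

\begin{theorem}\label{thm:technical}
There are absolute constants $T,c_1>0$ and $g_0$ with the following property. Let $X$ be a $T$-good surface of genus $g\ge g_0$, let $E$ and $F$ be polystable bundles on $X$, and let $b\in H^1(X,\Hom(E,F))$. Assume that either
\begin{enumerate}
\item[(i)] $\mu(E)\ge\mu(F)$ and $b=0$, or
\item[(ii)] $\deg E=\deg F=0$.
\end{enumerate}
Suppose that for all but finitely many $x\in X$ there are a nonzero $R\in\Hom(E_x,F_x)$ and endomorphisms $\Theta\in\End(E)$, $\Theta'\in\End(F)$ such that
\begin{equation}\label{eq:hyp}
\delta_x(R)=\Theta' b-b\,\Theta .
\end{equation}
Then $\rk E+\rk F\ge c_1g/\log g$.
\end{theorem}

We enlarge $g_0$ so that $g_0\geq3$ and every versal family of genus $g\ge g_0$ has a $T$-good fiber. We then choose $c\le c_1/3$ so small that $cg/\log g<1$ for $2\le g<g_0$. The results of the introduction are vacuous for those $g$, so from now on $g\ge g_0$.

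\subsection{An application: proof of Theorem~\ref{thm:vhs}}
Let $\VV$ be a variation on a versal family $\cC\to M$. The monodromy group of $\VV$ on a fiber does not depend on the fiber, so we may work on a $T$-good fiber $X=\cC_m$. Let $\cE$ be the restriction to $X$ of the sum of the Hodge bundles. The Higgs field of $\VV$ is a map
\[ \theta\colon T_{\cC}|_X\longrightarrow \Hom(\cE,\cE). \]
Let $\theta_X$ be its restriction to $T_X$. If $\theta_X=0$, then the Hodge metric is parallel along $X$, and $\VV|_X$ is unitary. Suppose that $\theta_X\ne0$.

We recall two consequences of the curvature formula for Hodge bundles \cite{Sc,Si}. The bundle $\cE$ has degree zero, and its $\theta_X$-invariant subbundles have degree at most zero. Also, the sum of the Hodge bundles of index at least $p$ has positive degree if $\theta_X$ is nonzero on the one of index $p$. It follows that $\cE$ is not semistable, and that its maximal destabilizing subbundle $\cE_1$ is not $\theta_X$-invariant. So $\theta_X$ induces a nonzero map
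\[ \psi\colon T_X\longrightarrow\Hom(\cE_1,\cE/\cE_1), \]
which extends to $T_\cC|_X$.

The connecting map of $0\to T_X\to T_\cC|_X\to T_mM\otimes\mathcal O_X\to0$ is the Kodaira--Spencer map, which is onto. Hence $H^1(X,T_X)\to H^1(X,T_\cC|_X)$ is zero, and $\psi$ induces zero on $H^1$. In particular $\delta_x(\psi(\partial_z))=0$ for every $x$. Whenever $\psi(x)\ne0$, we obtain a nonzero map $\cE_1\to(\cE/\cE_1)(x)$.

Filter $\cE_1$ and $\cE/\cE_1$ so that the quotients are stable, by refining their Harder--Narasimhan filtrations. For each such $x$ there are quotients $E$ of the first filtration and $F$ of the second that admit a nonzero map $E\to F(x)$. One pair $(E,F)$ occurs for infinitely many $x$, and therefore admits such a map for all $x$, by semicontinuity. Since $\mu(E)>\mu(F)$, each of these maps has a nonzero principal part $R/z$, and $\delta_x(R)=0$. Case (i) of Theorem~\ref{thm:technical} gives
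\[ \rk\VV\ge\rk E+\rk F\ge c_1g/\log g, \]
contrary to the hypothesis. \qed

\subsection{Outline of the proof of Theorem~\ref{thm:technical}}
We choose points $x_1,\dots,x_n$ that are far apart, with $n$ of order $g$. Equation \eqref{eq:hyp} gives a one-form $\tau_j$ of bounded energy whose primitive oscillates by a definite amount near $x_j$. We also choose loops $\gamma_1,\dots,\gamma_n$, all based at one point, such that $\gamma_i$ passes near $x_i$.

The period of $\tau_j$ along $\gamma_i$ is a sum of two expressions of commutator type. After evaluation on a vector and a covector, these periods form a matrix of rank at most $2(\rk E+\rk F)$. This is shown in Section~\ref{sec:exterior}. In Section~\ref{sec:remainder} we make the loops out of random walks of length about $\log g$. On average, the diagonal periods are then bounded below, while each column has squared norm $O(\log g)$. A matrix with these properties has rank of order at least $n/\log g$.

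\section{Exterior power argument}\label{sec:exterior}

In this section $E$ and $F$ are Hermitian bundles with unitary connections on a surface $X$. We write $\nabla$ for the induced connection on $\Hom(E,F)$, and $\|\cdot\|$ for the Hilbert--Schmidt norm of a linear map.

\subsection{Periods}
Let $\gamma\colon[0,1]\to X$ be a piecewise smooth path, and let $\Pi^E$, $\Pi^F$ denote parallel transport along it. The \emph{period} of a $\Hom(E,F)$-valued one-form $\tau$ is
\[ \per_\gamma(\tau)=\int_0^1\Pi^F_{t\to1}\circ\tau(\dot\gamma(t))\circ\Pi^E_{0\to t}\,dt\ \in\ \Hom(E_{\gamma(0)},F_{\gamma(1)}). \]
The period along a concatenation is the sum of the periods along the pieces, each composed with unitary maps. Reversing a path does not change the norm of a period. If $f$ is a section of $\Hom(E,F)$, $b$ is a one-form, and $\Theta,\Theta'$ are parallel endomorphisms of $E,F$, then
\begin{align}
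\per_\gamma(\nabla f)&=f(\gamma(1))\,\Pi^E_\gamma-\Pi^F_\gamma\, f(\gamma(0)),\label{eq:exact}\\
\per_\gamma(\Theta'b-b\Theta)&=\Theta'\per_\gamma(b)-\per_\gamma(b)\,\Theta.\label{eq:comm}
\end{align}

\subsection{Powers of an odd class}
The proof of the next lemma is phrased as in \cite[\S4]{Gr}, on a torus. The lemma itself is elementary, and the point will be the choice of the coefficients $H$.

\begin{lemma}\label{lem:odd}
Let $H$ be a complex vector space of dimension $k$. Let $\iota_1,\dots,\iota_n\in H$ and $\kappa_1,\dots,\kappa_n\in H^\vee$, and put $N_{ij}=\langle\iota_i,\kappa_j\rangle$. Then $N$ has rank at most $k$, and
\[ \sum_j|N_{jj}|\le\sqrt k\,\Big(\sum_{i,j}|N_{ij}|^2\Big)^{1/2}. \]
\end{lemma}

\begin{proof}
Let $e_1,\dots,e_n,e'_1,\dots,e'_n$ be a basis for the first cohomology of a $2n$-torus. The class $\omega=\sum N_{ij}e_ie'_j$ is the contraction of $\iota\cup\kappa$, where $\iota=\sum e_i\otimes\iota_i$ and $\kappa=\sum e'_j\otimes\kappa_j$. Since $\iota$ has odd degree, $\iota^{k+1}$ has coefficients in the alternating part of $H^{\otimes(k+1)}$, which is zero. Therefore $\omega^{k+1}=0$. The coefficients of $\omega^{k+1}$ are $\pm(k+1)!$ times the minors of $N$ of size $k+1$, so $\rk N\le k$.

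Multiply the rows of $N$ by unit scalars to make the diagonal nonnegative. The trace is at most the sum of the singular values, at most $k$ of which are nonzero. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Decomposing the period matrix}

\begin{proposition}\label{pro:rank}
Let $b$ be a $\Hom(E,F)$-valued one-form. For $1\le j\le n$, let
\[ \tau_j=\nabla f_j+\Theta'_jb-b\,\Theta_j, \]
where $f_j$ is a smooth section and $\Theta_j,\Theta'_j$ are parallel endomorphisms. Let $\gamma_1,\dots,\gamma_n$ be loops based at a common point $y$, and put $Z_{ij}=\per_{\gamma_i}(\tau_j)$. Then
\[ \Big(\sum_j\|Z_{jj}\|\Big)^2\le 8(\rk E+\rk F)\sum_{i,j}\|Z_{ij}\|^2 . \]
\end{proposition}

\begin{proof}
Fix $v\in E_y$ and $\xi\in F_y^\vee$, and put $N_{ij}=\xi Z_{ij}v$ and $b_i=\per_{\gamma_i}(b)$. Evaluating all sections at $y$, define
\begin{align*}
\iota_i&=\big(\Pi^E_{\gamma_i}v,\ \xi\Pi^F_{\gamma_i},\ b_iv,\ \xi b_i\big)\ \in\ H:=E_y\oplus F_y^\vee\oplus F_y\oplus E_y^\vee,\\
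\kappa_j&=\big(\xi f_j,\ -f_jv,\ \xi\Theta'_j,\ -\Theta_jv\big)\ \in\ H^\vee .
\end{align*}
By \eqref{eq:exact} and \eqref{eq:comm} we have $N_{ij}=\langle\iota_i,\kappa_j\rangle$. So Lemma~\ref{lem:odd} applies with $k=2(\rk E+\rk F)$.

Now let $v$ and $\xi$ be independent standard complex Gaussian vectors. For any linear map $Z$, we have $\EE|\xi Zv|^2=\|Z\|^2$ and
\[ \EE|\xi Zv|^4=2\,\EE|Zv|^4\le4\|Z\|^4 . \]
H\"older's inequality then gives $\EE|\xi Zv|\ge\frac12\|Z\|$. Taking expectations in Lemma~\ref{lem:odd} and using the concavity of the square root, we get
\[ \tfrac12\sum_j\|Z_{jj}\|\le\sqrt k\,\Big(\sum_{i,j}\|Z_{ij}\|^2\Big)^{1/2}.\qedhere \]
\end{proof}

\section{Completing the proof of Theorem~\ref{thm:technical}}\label{sec:remainder}

For a one-form $\tau$, put $|\tau|^2=\|\tau(e_1)\|^2+\|\tau(e_2)\|^2$, where $e_1,e_2$ is an orthonormal frame. The norm $\|\tau\|_2=(\int|\tau|^2)^{1/2}$ is conformally invariant. We write $A=4\pi(g-1)$ for the area of $X$, and $V$ for the area of a hyperbolic disc of radius $T$.

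Fix a smooth function $\chi$ on the unit disc that equals $1$ near $0$ and vanishes for $|z|\ge\frac12$. Put
\[ \alpha_0=\dbar\big((1-\chi)/z\big),\qquad a_0=\|\alpha_0\|_2 . \]
The form $\alpha_0$ is smooth and is supported in $|z|\le\frac12$.

\subsection{A random walk}
A \emph{step} from $z\in X$ is the geodesic $t\mapsto\exp_z(tW)$, $0\le t\le1$. Here $W$ is a random tangent vector, chosen so that in the universal cover the endpoint is uniform in the disc of radius $T$ around $z$. Put
\[ P_t\phi(z)=\EE\,\phi(\exp_z(tW)),\qquad P=P_1 . \]
The Liouville measure is invariant under the geodesic flow and under reversal. So each $P_t$ is a self-adjoint contraction of $L^2(X)$ that preserves integrals.

On an eigenfunction of the Laplacian with eigenvalue $s(1-s)$, the operator $P$ acts by the mean, over a disc of radius $T$, of the spherical function
\[ \phi_s(t)=\frac1{2\pi}\int_0^{2\pi}(\cosh t+\sinh t\cos\vartheta)^{-s}\,d\vartheta , \]
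where $t$ is the distance to the center. Define $\sigma\in(0,\frac12)$ by $\sigma(1-\sigma)=10^{-3}$. If $s(1-s)\ge10^{-3}$, we may take $\sigma\le\operatorname{Re}s\le\frac12$. Then $|\phi_s|\le\phi_{\operatorname{Re}s}\le\phi_\sigma$, because for real $s$ the function $\phi_s(t)$ is convex in $s$ and invariant under $s\mapsto1-s$. Moreover $\phi_\sigma(t)\to0$ as $t\to\infty$.

We can therefore fix an absolute constant $T$ with the following properties.
\begin{itemize}
\item On every $T$-good surface, $P$ has norm at most $\frac12$ on functions of mean zero.
\item In the Poincar\'e model, at least half the area of the disc of radius $T$ around $0$ lies in $|z|\ge\frac12$.
\item $V\ge1$ and $4a_0TV^{-1/2}\le\frac1{32}$.
\end{itemize}
Put $L=\lceil\log_2A\rceil$, and choose $g_0$ so that $A\ge16$ and $2a_0TLA^{-1/2}\le\frac1{32}$ for all $g\ge g_0$. A \emph{walk} $w$ consists of $L$ successive steps. We write $\EE_z$ for expectation over walks that start at $z$.

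\begin{lemma}\label{lem:walk}
Let $X$ be $T$-good, of genus $g\ge g_0$, and let $E,F$ carry unitary connections. Let $B$ be the disc of radius $T$ around a point of injectivity radius at least $2T$.
\begin{enumerate}
\item[(a)] For $z\in B$, the endpoint of a walk from $z$ has a density $\nu_z$, and $\int_X\min(\nu_z,1/A)\ge\frac34$.
\item[(b)] If $\|\tau\|_2\le2a_0$, then $\displaystyle\frac1V\int_B\EE_z\|\per_w(\tau)\|\,dz\le\frac1{16}$.
\item[(c)] Suppose that $\tau=\nabla f$, or that the connections are flat and $\tau$ is a harmonic $(0,1)$-form. Then $\displaystyle\int_X\EE_z\|\per_w(\tau)\|^2\,dz\le LT^2\|\tau\|_2^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The injectivity radius at $z$ is at least $T$, so after one step the density has $L^2$ norm $V^{-1/2}\le1$. Therefore $\|\nu_z-1/A\|_1\le A^{1/2}2^{1-L}\le\frac12$, which gives the claim.

(b) Start at a uniform point of $B$, and let $\lambda_k$ be the density after $k$ steps. Then $\|\lambda_k\|_2\le A^{-1/2}+2^{-k}V^{-1/2}$. The expected norm of the period along the next step is at most
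\[ T\int_0^1\langle\lambda_k,P_t|\tau|\rangle\,dt\le T\|\lambda_k\|_2\|\tau\|_2 . \]
Summing over $0\le k<L$ gives at most $2a_0T(LA^{-1/2}+2V^{-1/2})\le\frac1{16}$.

(c) For a single step and any $\tau$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:onestep}
\int_X\EE_z\|\per_{\rm step}(\tau)\|^2\,dz\le T^2\int_0^1\!\!\int_XP_t|\tau|^2\,dt=T^2\|\tau\|_2^2 .
\end{equation}
So it is enough to show that the integral for a walk is at most $L$ times the integral for a step.

Suppose that $\tau=\nabla f$. Let $Qf(z)$ be the expected value of $f$ at the end of a step from $z$, transported back to $z$ along the step. By reversal, $Q$ is a self-adjoint contraction on $L^2$ sections. By \eqref{eq:exact}, the two integrals are $2\langle(1-Q^L)f,f\rangle$ and $2\langle(1-Q)f,f\rangle$. The claim follows from the inequality $1-t^L\le L(1-t)$ on $[-1,1]$.

In the other case, trivialize the flat bundles on the universal cover. There $\tau=dU$ with $U$ antiholomorphic. By the mean value property, the values of $U$ at the successive endpoints of a lifted walk form a martingale, so the increments are orthogonal. Their norms are the norms of the periods along the steps. Since the walk preserves area, each of the $L$ increments contributes the left side of \eqref{eq:onestep}.
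\end{proof}

\subsection{The forms}
Assume the hypotheses of Theorem~\ref{thm:technical}. Consider the points of injectivity radius at least $2T$ at which \eqref{eq:hyp} has a solution with $R\neq0$. Choose a maximal subset $x_1,\dots,x_n$ of them with pairwise distances at least $3T$. The discs of radius $3T$ around the $x_j$ cover at least half the area of $X$. So
\begin{equation}\label{eq:n}
n\ge c_2g
\end{equation}
for an absolute constant $c_2>0$. Let $B_j$ be the disc of radius $T$ around $x_j$, with its Poincar\'e coordinate $z$. The closures of these discs are disjoint.

Choose a nonnegative two-form $\varpi$ of integral $1$ that vanishes on every $B_j$. By the Narasimhan--Seshadri theorem \cite{NS,Do}, a polystable bundle has a Hermitian metric whose curvature is a scalar two-form. After multiplying the metrics by positive functions, we may assume that $i$ times the curvature is $2\pi\mu(E)\varpi$ on $E$ and $2\pi\mu(F)\varpi$ on $F$. Both Chern connections are then flat on the discs $B_j$, and in case (ii) they are flat everywhere. Holomorphic endomorphisms of $E$ and $F$ are parallel, because the endomorphism bundles are flat and unitary. For a smooth section $f$ of $\Hom(E,F)$, integration by parts gives
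\begin{equation}\label{eq:bochner}
\|\partial f\|_2^2=\|\dbar f\|_2^2+2\pi(\mu(F)-\mu(E))\int_X\|f\|^2\varpi\ \le\ \|\dbar f\|_2^2 .
\end{equation}

Trivialize $E$ and $F$ on each $B_j$ by parallel unitary frames. Choose a solution $R_j,\Theta_j,\Theta_j'$ of \eqref{eq:hyp} at $x_j$ with $\|R_j\|=1$. The form $\alpha_j=R_j\alpha_0$ on $B_j$, extended by zero, represents $\delta_{x_j}(R_j)$ up to a sign, which we absorb into $\Theta_j$ and $\Theta_j'$. Represent $b$ by its harmonic form. The Hodge decomposition of $\alpha_j$ is then
\[ \alpha_j=\dbar f_j+\beta_j,\qquad \beta_j=\Theta'_jb-b\,\Theta_j . \]
In case (i) we have $\beta_j=0$, and in case (ii) the form $\beta_j$ is closed. Put
\[ \tau_j=\nabla f_j+\beta_j=\alpha_j+\partial f_j . \]
These forms are of the kind considered in Proposition~\ref{pro:rank}. By \eqref{eq:bochner} and the orthogonality of the Hodge decomposition,
\begin{equation}\label{eq:energy}
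\|\tau_j\|_2,\ \|\nabla f_j\|_2,\ \|\beta_j\|_2\ \le\ 2a_0 .
\end{equation}
On each disc $B_i$ the form $\tau_j$ is closed, so it equals $du_{ij}$ for a matrix-valued function $u_{ij}$.

\begin{lemma}\label{lem:signal}
If $z^+$ and $z^-$ are independent uniform points of $B_j$, then $\EE\|u_{jj}(z^+)-u_{jj}(z^-)\|\ge\frac12$.
\end{lemma}

\begin{proof}
Since $\dbar u_{jj}=\alpha_j$, we have $u_{jj}=(1-\chi)R_j/z+h$ with $h$ holomorphic. Let $\epsilon(z)=z/|z|$ for $|z|\ge\frac12$, and let $\epsilon(z)=0$ otherwise. Both $\epsilon$ and $\epsilon h$ have mean zero on every circle around the origin. Therefore
\[ \EE\big[\epsilon(z^+)\,(u_{jj}(z^+)-u_{jj}(z^-))\big]=R_j\cdot\EE\big[\mathbf 1_{|z^+|\ge1/2}\,/\,|z^+|\big]. \]
The right side has norm at least $\frac12$, and $|\epsilon|\le1$.
\end{proof}

\subsection{The loops}
Choose a uniform point $y\in X$ and uniform points $z_i^+,z_i^-\in B_i$, all independently. Given these points, do the following independently for each $z=z_i^\pm$. With probability $\min(1,A\nu_z(y))$, declare $z$ to be \emph{linked}, and choose a walk $w_i^\pm$ from $z$ conditioned to end at $y$.

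Condition on all the $z_i^\pm$ and average over $y$. The density of the endpoint of the chosen walk is then $\min(1/A,\nu_z)\le\nu_z$. This has two consequences.
\begin{itemize}
\item On the event that $z$ is linked, the law of the chosen walk is dominated by the law of an unconditioned walk from $z$.
\item By Lemma~\ref{lem:walk}(a), the points $z_i^+$ and $z_i^-$ are both linked with conditional probability at least $\frac12$.
\end{itemize}
If both are linked, let $\gamma_i$ run from $y$ backwards along $w_i^-$, then inside $B_i$ from $z_i^-$ to $z_i^+$, and then along $w_i^+$ to $y$. Otherwise let $\gamma_i$ be the constant loop at $y$. Put $Z_{ij}=\per_{\gamma_i}(\tau_j)$.

\begin{proposition}\label{pro:moments}
There is an absolute constant $C$ such that, for every $j$,
\[ \EE\|Z_{jj}\|\ge\tfrac18\qquad\text{and}\qquad\sum_i\EE\|Z_{ij}\|^2\le CL . \]
\end{proposition}

\begin{proof}
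When both points of $B_i$ are linked, $Z_{ij}$ is a sum of three terms, whose norms are
\[ \|\per_{w_i^-}(\tau_j)\|,\qquad\|u_{ij}(z_i^+)-u_{ij}(z_i^-)\|,\qquad\|\per_{w_i^+}(\tau_j)\| . \]
Otherwise $Z_{ij}=0$.

Take $i=j$. By Lemma~\ref{lem:signal}, the middle term contributes at least $\frac12\cdot\frac12$ to the expectation. By domination, \eqref{eq:energy} and Lemma~\ref{lem:walk}(b), each of the other two contributes at most $\frac1{16}$. This proves the first inequality.

For the second, we bound the three terms separately. The Poincar\'e inequality on a hyperbolic disc of radius $T$ gives
\[ \EE\|u_{ij}(z_i^+)-u_{ij}(z_i^-)\|^2\le C_T\int_{B_i}|\tau_j|^2, \]
where $C_T$ depends only on $T$. The discs are disjoint, so the sum over $i$ is at most $4C_Ta_0^2$. For either of the outer terms, domination and disjointness bound the sum over $i$ by
\[ \frac1V\int_X\EE_z\|\per_w(\tau_j)\|^2\,dz\le\frac{2LT^2}V\big(\|\nabla f_j\|_2^2+\|\beta_j\|_2^2\big)\le\frac{16a_0^2T^2}{V}\,L . \]
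Here we have used Lemma~\ref{lem:walk}(c) and \eqref{eq:energy}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:technical}}
Proposition~\ref{pro:rank} holds for every outcome of the random choices. Take expectations and apply Proposition~\ref{pro:moments}:
\[ \Big(\frac n8\Big)^2\le\EE\Big(\sum_j\|Z_{jj}\|\Big)^2\le8(\rk E+\rk F)\,nCL . \]
Thus $\rk E+\rk F\ge n/(512\,CL)$. By \eqref{eq:n} and the definition of $L$, this is at least $c_1g/\log g$ for an absolute constant $c_1>0$. \qed

\section{Finiteness by the method of Landesman and Litt}\label{sec:finite}

We now deduce Theorem~\ref{thm:main}. The steps are those of \cite{LL1}. We give the proofs because each use of the rank bound has to be replaced. Throughout, $g\ge g_0$, and ``unitary'' means conjugate to a unitary representation.

\subsection{Results that we quote}

\begin{fact}[Schmid \cite{Sc}, Deligne \cite{De}]\label{fact:fixed}
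A polarizable complex variation of Hodge structure on a smooth quasi-projective variety has semisimple monodromy, and the Hodge components of a flat global section are flat.
\end{fact}

\begin{fact}[{Mochizuki \cite[Theorem 10.5]{Mo}}]\label{fact:deform}
Let $Y$ be a smooth connected quasi-projective variety. Every connected component of $\Hom(\pi_1(Y),\GL_r(\CC))$ contains the monodromy of a polarizable complex variation of Hodge structure.
\end{fact}

\begin{fact}[{Esnault--Groechenig \cite[Theorem 1.1]{EG}}]\label{fact:integral}
Let $\VV$ be an irreducible local system on such a variety $Y$. Suppose that $\det\VV$ has finite order, that the local monodromies around the boundary of a good compactification are quasi-unipotent, and that $H^1(Y,\End^0\VV)=0$, where $\End^0$ denotes trace-free endomorphisms. Then $\VV$ is defined over the ring of integers of a number field.
\end{fact}

The rigidity hypothesis in \cite{EG} is the vanishing of a subspace of $H^1(Y,\End^0\VV)$, so it follows from the one stated here.

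\begin{fact}[Aramayona--Souto \cite{AS}]\label{fact:twist}
Let $g\ge3$, and let $\Gamma$ have finite index in the mapping class group $\Mod_{g,1}$ of a surface with one marked point. Every multitwist in $\Gamma$ acts quasi-unipotently in every finite-dimensional complex representation of $\Gamma$.
\end{fact}

\subsection{Extending a representation over a versal family}

\begin{lemma}\label{lem:extend}
Any finite collection of irreducible canonical representations of $\pi$ extends to local systems on the total space of a single versal family. The extensions can be chosen to have determinants of finite order, and to be unitary when the given representations are.
\end{lemma}

\begin{proof}
These properties survive base change, so it suffices to treat one representation $\rho$, of rank $r$. Choose a versal family with a section, such that $\Gamma=\pi_1(M)$ fixes the class of $\rho$. For $\phi\in\Gamma$ there is an $S_\phi\in\SL_r(\CC)$ with $\rho\circ\phi=S_\phi\rho S_\phi^{-1}$. By Schur's lemma it is unique up to the group $\mu_r$ of $r$th roots of unity.

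The obstruction to making $\phi\mapsto S_\phi$ a homomorphism lies in $H^2(\Gamma,\mu_r)\subset H^2(M,\mu_r)$. It is an \'etale cohomology class of positive degree, so it vanishes after an \'etale base change. Then $(\gamma,\phi)\mapsto\rho(\gamma)S_\phi$ is a representation of $\pi_1(\cC)=\pi\rtimes\Gamma$.

If $\rho$ is unitary, then $S_\phi$ rescales the invariant Hermitian form, and preserves it because $\det S_\phi=1$. Finally, the character $\det\rho$ is fixed by a nonzero power of every Dehn twist. So its value on every nonseparating simple curve is a root of unity, and it has finite order.
\end{proof}

\subsection{Cohomology classes with finite orbit}
Consider triples $(\rho_1,\rho_2,\eta)$, where $\rho_1,\rho_2$ are representations of $\pi$ and $\eta\in H^1(\pi;\Hom(\rho_1,\rho_2))$. The group $\Mod_g$ acts on their isomorphism classes. We call a triple \emph{canonical} if its orbit is finite.

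\begin{theorem}\label{thm:triple}
Let $(\rho_1,\rho_2,\eta)$ be a canonical triple, where $\rho_1$ and $\rho_2$ are unitary. If $\rk\rho_1+\rk\rho_2<c_1g/\log g$, then $\eta=0$.
\end{theorem}

\begin{proof}
The irreducible summands of $\rho_1$ and $\rho_2$ are canonical. Extend them by Lemma~\ref{lem:extend}, using the same extension for isomorphic summands. Taking direct sums gives unitary extensions $\VV_1,\VV_2$ on a versal family $q\colon\cC\to M$, on which the group $\mathbb A=\Aut(\rho_1)\times\Aut(\rho_2)$ acts. We may assume that $\Gamma=\pi_1(M)$ fixes the class of the triple, and that the fiber $X$ over the base point is $T$-good. Let $E$ and $F$ be the holomorphic bundles on $X$ defined by $\rho_1$ and $\rho_2$. They are polystable of degree zero.

The local system $R^1q_*\Hom(\VV_1,\VV_2)$ is a polarizable complex variation of Hodge structure, with fiber
\[ H=H^0(X,K_X\otimes\Hom(E,F))\oplus H^1(X,\Hom(E,F)). \]
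Its Higgs field $\theta(\zeta)$, in a direction $\zeta\in H^1(X,T_X)$, is cup product with $\zeta$ on the first summand and zero on the second (see \cite{Zu,LL1}). Write $\eta=a+b$ according to this decomposition.

Let $\mathbb G\subset\GL(H)$ be the Zariski closure of the image of $\Gamma$. We claim that $\theta(\zeta)\in\Lie\mathbb G$. By Fact~\ref{fact:fixed}, the group $\mathbb G$ is reductive. So its Lie algebra is the annihilator of its invariant vectors in the spaces $H^{\otimes k}\otimes(H^\vee)^{\otimes l}$. By the same fact, each such vector is a sum of flat global sections of pure Hodge type, and these are killed by the Higgs field. This proves the claim.

The actions of $\Gamma$ and $\mathbb A$ on $H$ commute, and $\Gamma\eta\subset\mathbb A\eta$ because $\Gamma$ fixes the class of the triple. The elements of $\GL(H)$ that commute with $\mathbb A$ and send $\eta$ into $\mathbb A\eta$ form a constructible subgroup, which is therefore closed. Hence $\mathbb G\eta\subset\mathbb A\eta$, and
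\[ \theta(\zeta)\eta\in(\Lie\mathbb A)\,\eta . \]
The action of $\Lie\mathbb A$ preserves the two summands of $H$. Projecting to the second summand, we find $\Theta\in\End(E)$ and $\Theta'\in\End(F)$ such that
\[ \zeta\cup a=\Theta'b-b\,\Theta . \]

Take $\zeta=\delta_x(\partial_z)$, so that $\zeta\cup a=\delta_x(a(\partial_z))$. If $a\ne0$, this gives \eqref{eq:hyp} with $R\ne0$ for all but finitely many $x$. That contradicts case (ii) of Theorem~\ref{thm:technical}, so $a=0$. The same argument, applied on the same fiber to the complex conjugate triple, gives $\bar b=0$.
\end{proof}

\begin{corollary}\label{cor:ss}
A canonical representation $\rho$ of rank at most $cg/\log g$ whose semisimplification is unitary is semisimple.
\end{corollary}

\begin{proof}
Let $\rho_2$ be the socle of $\rho$, and let $\rho_1$ be the socle of $\rho/\rho_2$. Let $\eta$ be the class of the extension of $\rho_1$ by $\rho_2$ contained in $\rho$. The construction is functorial, so the triple is canonical, and $\eta=0$ by Theorem~\ref{thm:triple}. Since $\rho_2$ is the largest semisimple subrepresentation, this forces $\rho_1=0$.
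\end{proof}

\subsection{Unitarity}

\begin{proposition}\label{pro:unitary}
Every irreducible canonical representation $\rho$ of rank $r\le cg/\log g$ is unitary.
\end{proposition}

\begin{proof}
Extend $\rho$ to a point of the affine variety $\mathcal R=\Hom(\pi_1(\cC),\GL_r(\CC))$, where $\cC\to M$ is versal. The restriction to $\pi$ of any point of $\mathcal R$ is canonical. By Fact~\ref{fact:deform} and Theorem~\ref{thm:vhs}, the connected component of our point contains a point whose restriction $\rho_0$ to $\pi$ is unitary.

Let $Y\subset\mathcal R$ be the closed subset of points whose restriction to $\pi$ has the same character as $\rho_0$. We show that $Y$ contains every irreducible component of $\mathcal R$ that it meets. Then $Y$ is a union of connected components, so $\rho$ and $\rho_0$ have the same character and are isomorphic.

Let $\sigma\in Y$. By Corollary~\ref{cor:ss}, the representation $\rho'=\sigma|_\pi$ is semisimple, and therefore unitary. An irreducible component through $\sigma$ is a union of irreducible curves through $\sigma$, or is a point. So it suffices to show that the character of $\sigma_t|_\pi$ is constant for every formal arc $\sigma_t\colon\pi_1(\cC)\to\GL_r(\CC[[t]])$ with $\sigma_0=\sigma$.

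Suppose inductively that $k\ge1$ and that, after conjugation,
\[ \sigma_t(\gamma)\equiv(1+t^k\eta(\gamma))\,\rho'(\gamma)\pmod{t^{k+1}}\qquad(\gamma\in\pi). \]
Then $\eta$ is a cocycle with values in $\Hom(\rho',\rho')$. For $\phi\in\pi_1(\cC)$, write $\sigma_t(\phi)=\sum S_it^i$, and compare the coefficients of $t^k$ in
\[ \sigma_t(\phi)\,\sigma_t(\gamma)=\sigma_t(\phi\gamma\phi^{-1})\,\sigma_t(\phi). \]
With $\gamma'=\phi\gamma\phi^{-1}$ and $S=S_kS_0^{-1}$, the result is
\[ \eta(\gamma')-S_0\eta(\gamma)S_0^{-1}=S-\rho'(\gamma')S\rho'(\gamma')^{-1}. \]
So $\pi_1(\cC)$ fixes the class of the triple $(\rho',\rho',[\eta])$, which is therefore canonical. Since $2r<c_1g/\log g$, Theorem~\ref{thm:triple} shows that $\eta$ is a coboundary. Conjugating by a matrix congruent to $1$ modulo $t^k$, we obtain $\sigma_t|_\pi\equiv\rho'$ modulo $t^{k+1}$. This completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
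Suppose first that $\rho$ is irreducible, so that it is unitary by Proposition~\ref{pro:unitary}. Let $\VV$ be an extension to a versal family $q\colon\cC\to M$ as in Lemma~\ref{lem:extend}. We check the remaining hypotheses of Fact~\ref{fact:integral}.

We have $q_*\End^0\VV=0$ by Schur's lemma. A global section of $R^1q_*\End^0\VV$ gives a canonical triple $(\rho,\rho,\eta)$, so it is zero by Theorem~\ref{thm:triple}. The Leray spectral sequence gives $H^1(\cC,\End^0\VV)=0$.

The action of an element of $\pi_1(\cC)$ on $\End\VV$ is determined by its conjugation action on $\pi$. So this representation factors through the stabilizer of the class of $\rho$ in $\Mod_{g,1}\subset\Aut(\pi)$, which has finite index. By stable reduction, some power of a loop around a boundary divisor maps to a multitwist in $\Mod_{g,1}$. By Fact~\ref{fact:twist}, the ratios of the eigenvalues of this loop on $\VV$ are roots of unity. The determinant has finite order, so the eigenvalues are roots of unity too.

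Thus $\rho$ is defined over the ring of integers of a number field. Each of its Galois conjugates is irreducible and canonical, and so is unitary by Proposition~\ref{pro:unitary}. The image of $\rho$ therefore preserves a lattice in the sum of these conjugates, and is bounded there. So it is finite.

Now let $\rho$ be any canonical representation of rank at most $cg/\log g$. Its irreducible constituents are canonical, so they have finite image. By Corollary~\ref{cor:ss}, $\rho$ is their direct sum. \qed

\subsection{Proof of Corollary~\ref{cor:geometric}}
Let $\mathbb L$ be a local system of geometric origin on a very general curve $X$, and let $h\colon Y\to U\subset X$ be as in the definition. Spread out $(X,U,h)$ over a smooth irreducible variety $S$ defined over $\overline{\mathbb Q}$, so that the given data lie over a $\overline{\mathbb Q}$-generic point. After shrinking $S$, we may assume that the open curves form a fiber bundle, and that $R^ih_*\CC$ extends to a local system on its total space. Since $X$ is very general, $S$ dominates $\cM_g$. So the image of $\pi_1(S)$ in $\Mod_g$ has finite index.

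The group $\pi_1(S)$ fixes the isomorphism class of the local system $R^ih_*\CC$ on $U$, which is semisimple by Fact~\ref{fact:fixed}. It therefore permutes the finitely many isomorphism classes of its summands. One of these is $\mathbb L|_U$, and $\pi_1(U)\to\pi_1(X)$ is onto. So $\mathbb L$ is canonical, and Theorem~\ref{thm:main} applies.

For an abelian scheme $h$, take $\mathbb L=R^1h_*\CC$. If its monodromy is finite, then the period map is constant on a finite cover of $X$, by Fact~\ref{fact:fixed}. So the family is isotrivial. \qed

\end{document}
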